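\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dir}{\mathcal{D}}
\newcommand{\Pen}{\mathcal{R}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\re}{Re}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Prescribed degenerate singularities]{Prescribed degenerate singularities in the high activation energy limit in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the limits as $\epsilon\to0$ of planar solutions of
$$\Delta u_\epsilon=\beta_\epsilon(u_\epsilon),$$
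where $\beta_\epsilon(s)=\frac1\epsilon\beta(\frac s\epsilon)$ and $\beta$ is any Lipschitz reaction term of combustion type with integral $\frac12$.

An almost everywhere positive function on a simply connected domain is such a limit on every relatively compact subdomain {\em if and only if} it is a domain variation solution with slope at most $1$ on its free boundary. In particular the cross and the triple junction are limits, and we find the largest disks on which this holds. This settles a question of Roquejoffre which Weiss and Zhang had answered in part.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the equation
\begin{equation}\label{E}
\Delta u_\epsilon=\beta_\epsilon(u_\epsilon),\qquad \beta_\epsilon(s)=\frac1\epsilon\beta\Big(\frac s\epsilon\Big),
\end{equation}
which models a flame with activation energy of order $1/\epsilon$ (see \cite{BCN}). We assume only that $\beta$ is Lipschitz continuous, positive on $(0,1)$, zero elsewhere, and has integral $\frac12$. For non-negative solutions the formal limit as $\epsilon\to0$ is the Bernoulli problem
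\begin{equation}\label{fbp}
\Delta u=0\ \text{ in }\{u>0\},\qquad |\nabla u|=1\ \text{ on }\partial\{u>0\}.
\end{equation}

Bounded families of solutions of \eqref{E} are locally uniformly Lipschitz by a theorem of L. Caffarelli \cite{Caf}, and C. Lederman and N. Wolanski \cite{LW} identified their limits as viscosity solutions. A non-negative limit is also a {\em domain variation solution} (see \cite{W,KW}). By this we mean a non-negative $u\in C(\Omega)\cap W^{1,2}_{\rm loc}(\Omega)$ which is harmonic in $\{u>0\}$ and satisfies
\begin{equation}\label{dv}
\int_\Omega\big(|\nabla u|^2+\chi_{\{u>0\}}\big)\dv\xi-2\nabla u\,D\xi\,\nabla u=0
\end{equation}
for all smooth vector fields $\xi$ with compact support. D. Kriventsov and G.~S. Weiss \cite{KW} proved that the free boundaries of limits are rectifiable, and that the slope on the two-sided part of the free boundary is almost everywhere at most $1$.

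Domain variation solutions can have {\em degenerate} free boundary points $x^0$, where $u(x^0+r\,\cdot)/r\to0$ as $r\to0$. The basic examples are the cross and the triple junction,
$$|x_1^2-x_2^2|\qquad\text{and}\qquad r^{3/2}|\cos(3\theta/2)|.$$
They cannot be approximated by stable classical solutions of \eqref{fbp}, because those are uniformly non-degenerate \cite{KaW}. J.-M. Roquejoffre asked whether they are limits of \eqref{E}. G.~S. Weiss and G. Zhang \cite[Theorem A]{WZ} gave a partial answer by constructing, under dihedral symmetry, a limit with at least one degenerate point. Their argument does not identify the limit or its order of vanishing.

The flat wedges $a|x_2|$, $0<a<1$, are known to be limits of classical solutions of \eqref{fbp}, namely of the periodic rows of hollow vortices found in \cite{BSS} (see \cite[Section 3.1]{KW}). M. Traizet \cite{T} constructed small hollow vortices near non-degenerate equilibria of point vortices. We know of no earlier result producing the cross or the triple junction.

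Our main theorem determines all planar limits whose zero set has measure zero. We call $U$ a {\em classical solution} on a smooth bounded domain $D'$ if the following holds: $U\in C(\overline{D'})$ is non-negative; its zero set consists of finitely many disjoint closed smooth Jordan domains in $D'$, called the {\em holes}; and $U$ is smooth up to the boundary of $\{U>0\}$ and solves \eqref{fbp}.

\begin{thma}
Let $\Omega\subset\R^2$ be a simply connected domain and let $u\in C(\Omega)$ be positive almost everywhere. The following are equivalent.
\begin{enumerate}
\item[1)] On every domain $D_0\subset\subset\Omega$, $u$ is the uniform limit of solutions $u_{\epsilon_k}$ of \eqref{E} for some sequence $\epsilon_k\to0$.
\item[2)] $u$ is a domain variation solution and $|\nabla u|\le1$ on $\{u=0\}$.
\item[3)] On every domain $D_0\subset\subset\Omega$, $u$ is the uniform limit of classical solutions which are defined on domains containing $\overline{D_0}$ and have convex holes with analytic boundaries.
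\item[4)] On every domain $D_0\subset\subset\Omega$ there are non-negative solutions $u_\epsilon$ of \eqref{E}, for all small $\epsilon$, such that $u_\epsilon\to u$ uniformly as $\epsilon\to0$.
\end{enumerate}
\end{thma}

In 2), the function $|\nabla u|$ is continuous by Lemma \ref{local}. No symmetry or smallness is assumed, and the set of these limits does not depend on $\beta$. Roquejoffre's question is answered by the cases $k=3$ and $k=4$ of the following consequence.

\begin{corb}
1) Let $k\ge3$ be an integer and $a>0$. The function $a\,r^{k/2}|\cos(k\theta/2)|$ is a limit of uniformly bounded solutions of \eqref{E} in $B_1$ if and only if $a\le2/k$.

2) Given distinct points $z_1,\dots,z_m\in B_1$ and integers $k_j\ge3$, there is a limit of uniformly bounded solutions in $B_1$ which has, for each $j$, a degenerate free boundary point at $z_j$ with vanishing order exactly $k_j/2$.
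\end{corb}

The possibility of arbitrarily high vanishing order had been suggested in \cite[Remark 6.5]{WZ}.

The main step is 2) $\Rightarrow$ 3). In Sections \ref{minmax} and \ref{critical} we run a min-max procedure for the Bernoulli energy over zero sets made of $N$ connected pieces, with $N$ large. As in the Simon--Smith theory of minimal surfaces (see \cite{CD}), the sets are deformed by isotopies. A second deformation opens slits of slope less than $1$, and Struwe's monotonicity trick \cite{Str} keeps the critical point close to $u$. In Section \ref{convergence} we show that the critical point is a classical solution. The gradient bound needed there comes from a family of quasiregular maps, an idea of Iwaniec, Kovalev and Onninen \cite{IKO}. Section \ref{eps} shows that every classical solution, stable or not, is a limit of \eqref{E}.

\section{Notation}
We identify $\R^2$ with $\mathbb{C}$ and write $\partial,\bar\partial$ for the complex derivatives. The open disk with center $x$ and radius $r$ is $B_r(x)$, and $B_r=B_r(0)$. The Lebesgue measure of $A$ is $|A|$, its characteristic function is $\chi_A$, and $t^\pm=\max(\pm t,0)$. We write $\per(A)$ for the perimeter of the convex hull of $A$; for a segment this is twice the length.

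For real $w\in W^{1,2}$ let $q_w=(2\partial w)^2$. For real $\rho$ and $\xi=\xi_1+i\xi_2$ we have
\begin{equation}\label{complex}
(|\nabla w|^2-\rho)\dv\xi-2\nabla w\,D\xi\,\nabla w=-2\re\big(q_w\bar\partial\xi+\rho\,\partial\xi\big).
\end{equation}

A {\em continuum} is a non-empty compact connected set. It is {\em non-trivial} if it is not a point. Convergence of compact sets is meant in the Hausdorff distance. If a continuum $A$ is not contained in a closed set $Q$, then every component of $A\cap Q$ meets $\partial Q$.

Suppose that a Lipschitz function $w$ vanishes on a continuum through $x$ of diameter at least $\kappa r$, where $0<\kappa\le1$. Then $w$ has a zero on each circle about $x$ of radius less than $\kappa r/2$. Poincar\'e's inequality, first on these circles and then on $B_r(x)$, gives
\begin{equation}\label{poincare}
\int_{B_r(x)}w^2\le C(\kappa)\,r^2\int_{B_r(x)}|\nabla w|^2 .
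\end{equation}

\section{Domain variation solutions in the plane}\label{structure}
Let $u$ be a domain variation solution in the simply connected domain $\Omega$, positive almost everywhere. Put $Z=\{u=0\}$, $q=q_u$ and $\mu=\Delta u$. This section collects standard facts about trajectories of quadratic differentials (cf. \cite{Strebel}).

\begin{lem}\label{local}
The function $q$ is holomorphic, so $|\nabla u|=|q|^{1/2}$ is continuous. Near each $x\in Z$ there are an integer $k\ge2$ and a conformal coordinate $\zeta$ centered at $x$ such that $u=|\re\zeta^{k/2}|$.
\end{lem}
\begin{proof}
Since $\chi_{\{u>0\}}=1$ a.e., \eqref{dv} and \eqref{complex} give $\bar\partial q=0$. If $q\equiv0$, then $u$ is a positive constant and $Z$ is empty. Otherwise let $k-2$ be the order of $q$ at $x$, and choose $\zeta$ with $q\,dz^2=(d\zeta^{k/2})^2$.

The rays $\re\zeta^{k/2}=0$ cut a small disk into $k$ sectors. A branch $h+iv$ of $\pm\zeta^{k/2}$ maps each sector onto a half disk in $\{h>0\}$. There $\nabla u=\pm\nabla h$ a.e., so $u=F(h)$ with $F(0)=0$ and $|F'|=1$ a.e. On each component of $\{F>0\}$ the function $F$ is affine, so it cannot vanish at both ends. As $F>0$ a.e., we get $F(h)=h$.
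\end{proof}

Thus $u$ is subharmonic, and $\mu$ is $2|\nabla u|$ times arc length on $Z$.

Given $D_0\subset\subset\Omega$, we enlarge it and use the Riemann mapping theorem to obtain Jordan domains with analytic boundaries
$$D_0\subset\subset D_1\subset\subset D_2\subset\subset D\subset\subset\Omega .$$
By Sard's theorem we may assume that $\partial D$ contains no zero of $q$ and meets $Z$ transversally. We also assume $Z\cap\overline D\ne\emptyset$, since otherwise $u$ is already a classical solution on $D$. Then $Z\cap\overline D$ is a finite graph without free ends in $D$, and by the maximum principle it has no cycles. Hence each edge lies on a simple path in $Z\cap\overline D$ with both ends on $\partial D$.

\begin{lem}\label{crosscut}
For all but finitely many $x\in Z\cap D$, the two gradient lines of $u$ issuing from $x$ reach $\partial D$ transversally without meeting a zero of $q$.
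\end{lem}
\begin{proof}
Along a gradient line $u$ increases strictly, so the line either reaches $\partial D$ or converges to a critical point of $u$ in $\{u>0\}$. There are finitely many critical points, and finitely many lines end at each.

If a line is tangent to $\partial D$, then $q\mathbf{t}^2$ is real at the point of contact, where $\mathbf{t}$ is the unit tangent of $\partial D$. By analyticity $q\mathbf{t}^2$ is real either at finitely many points or on all of $\partial D$. In the second case $q$ would have winding number $-2$ on $\partial D$, which is impossible for a holomorphic function.
\end{proof}

For such an $x$ the two lines form a crosscut of $D$ which meets $Z$ only at $x$. These crosscuts are disjoint and depend smoothly on $x$. If $I$ is a compact arc of such points, its crosscuts fill a closed strip $S$. On $S$ we have a conformal coordinate $h+iv$ with $u=|h|$. The crosscuts are the level lines of $v$, and $d\mu=2|dv|$ on $I$.

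Let $V:\overline D\to[0,1]$ be the Lipschitz function which is affine in $v$ on $S$ and equals $0$ and $1$ on the two sides of $S$. Since $Z\cap S=I$, a simple path through $I$ with ends on $\partial D$ can be oriented so that
\begin{equation}\label{path}
\gamma:[0,1]\to Z\cap\overline D,\qquad V(\gamma(0))=0,\quad V(\gamma(1))=1.
\end{equation}

\section{A min-max problem}\label{minmax}
In Sections \ref{minmax}--\ref{convergence} we keep the setting of Section \ref{structure} and assume in addition that
\begin{equation}\label{strict}
|\nabla u|<1\quad\text{on }Z.
\end{equation}
Put
$$\Dir(w)=\int_D|\nabla w|^2,\qquad \Pen(w)=\int_{D\setminus D_1}(w-u)^2,\qquad M=\max_{\overline D}u .$$

A {\em configuration} is an $N$-tuple $K=(K_1,\dots,K_N)$ of continua in $\overline{D_2}\cup(Z\cap\overline D)$. The continua may overlap. For fixed $N$ the configurations form a compact metric space. We also write $K$ for the union of the $K_i$, and $K_*$ for the union of the non-trivial ones.

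Let $G$ be the product of $u$ with a smooth cut-off function which is $0$ near $\overline{D_2}$ and $1$ near $\partial D$. Then $G$ vanishes on every configuration. For $s\in[0,1]$ let $w_{s,K}$ be the minimizer of $\Dir+s\Pen$ on $G+W_0^{1,2}(D\setminus K)$, let $e_s(K)$ be the minimum, and set
$$J_s(K)=e_s(K)-|K|.$$
By truncation $0\le w_{s,K}\le M$. Comparison with $(w_{s,K}-\sigma\phi)^+$, where $\sigma>0$ and $0\le\phi\in C_0^\infty(D_1)$, shows that $w_{s,K}$ is subharmonic in $D_1$.

We use the following theorem of \v Sver\'ak \cite{Sv} (see also \cite[Chapter 3]{HP}). If compact sets $K^k\subset\overline D$ with a bounded number of components converge to $K$, then $W_0^{1,2}(D\setminus K^k)$ converges to $W_0^{1,2}(D\setminus K)$ in the sense of Mosco. Consequently
\begin{equation}\label{cont}
(s,K)\mapsto w_{s,K}\in W^{1,2}(D)\quad\text{is uniformly continuous},
\end{equation}
and so is $(s,K)\mapsto e_s(K)$.

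Let $T=\{(t^1,t^2,t^3)\in[0,1]^3:t^1+t^2+t^3=1\}$, and let $\gamma_1,\dots,\gamma_N$ be paths in $Z\cap\overline D$ with ends on $\partial D$. A continuous family of configurations $K(t)$, $t=(t_1,\dots,t_N)\in T^N$, is {\em admissible} if for each $i$
$$\begin{array}{ll}
\gamma_i(0)\in K_i(t)&\text{when }t_i^1=0,\\
K_i(t)\text{ is a point}&\text{when }t_i^2=0,\\
\gamma_i(1)\in K_i(t)&\text{when }t_i^3=0.
\end{array}$$
Define $c(s)=\inf\sup_tJ_s(K(t))$, the infimum being taken over all admissible families. This is a non-decreasing function of $s$.

\begin{prop}\label{level}
For every $\eta>0$ we can choose $N$ and $\gamma_1,\dots,\gamma_N$ so that
$$\Dir(u)-\eta\le c(0)\le c(1)\le\Dir(u).$$
\end{prop}
\begin{proof}
The family $K_i(t)=\gamma_i([t_i^1,t_i^1+t_i^2])$ is admissible and $u$ vanishes on it. This proves the upper bound.

By Lemma \ref{crosscut} we can choose finitely many disjoint arcs $I_j$, with strips $S_j$ and functions $V_j$, such that $2M\mu(D\setminus\bigcup_jI_j)\le\eta/2$. Constants $C$ below may depend on this choice. Let $1/\ell$ be a large integer. We take one index $i=(j,\alpha)$ for each $j$ and each $\alpha\in\{\ell,2\ell,\dots,1-\ell\}$, and let $\gamma_i$ be the path \eqref{path} belonging to $I_j$.

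Given an admissible family, consider the non-zero vectors
$$f_i(t)=\Big(\min_{K_i(t)}V_j,\ \diam K_i(t),\ 1-\max_{K_i(t)}V_j\Big).$$
Dividing each by the sum of its entries, we get a continuous map $T^N\to T^N$ which sends every facet into itself. The linear homotopy to the identity preserves the boundary, so the map is onto. Hence there is a member $K$ of the family with $f_i=\lambda_i(\alpha,\ell,1-\alpha)$ for all $i$. Adding the first and third entries gives $\lambda_i=1-\operatorname{osc}_{K_i}V_j$, so $1-C\ell\le\lambda_i\le1$. For small $\ell$ it follows that
$$\ell/2\le\diam K_i\le\ell,\qquad K_i\text{ contains a point $x_i$ with }V_j(x_i)=\alpha .$$
In particular $|K|\le\pi N\ell^2\le C\ell$.

We bound $e_0(K)$ from below by a length--area argument. By density and truncation it suffices to consider Lipschitz functions $0\le w\le M$ which equal $u$ on $\partial D$, vanish on $K$, and satisfy $\Dir(w)\le\Dir(u)$. For $0<\alpha<1$ let $m_j(\alpha)$ be the minimum of $w$ on the crosscut $\{V_j=\alpha\}$.

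The points $x_i$ lie in the compact subset $\overline{D_2}\cup I_j$ of $D$. So for small $\ell$ the disk $B^i=B_{C\ell}(x_i)$ lies in $D$ and contains an arc of length $\ell$ of each crosscut with $\alpha\le V_j<\alpha+\ell$. By \eqref{poincare},
$$\int_\alpha^{\alpha+\ell}m_j^2\le\frac C\ell\int_{B^i}w^2\le C\ell\int_{B^i}|\nabla w|^2 .$$
These disks have bounded overlap because $V_j$ is Lipschitz. Therefore $\int_0^1m_j^2\le M^2\ell+C\ell\,\Dir(w)\le C\ell$.

On each crosscut, $w$ descends from its value on $Z$ to its minimum in a direction in which $u$ increases. Integrating in the coordinates $h,v$, we obtain
$$\int_{S_j}(\nabla w\cdot\nabla u)^-\ge\frac12\int_{I_j}(w-m_j\circ V_j)\,d\mu .$$
Moreover $|\nabla w|^2\ge2\nabla w\cdot\nabla u+4(\nabla w\cdot\nabla u)^--|\nabla u|^2$, and $\int_D\nabla w\cdot\nabla u=\Dir(u)-\int_Dw\,d\mu$. Hence
$$\Dir(w)\ge\Dir(u)-\frac\eta2-C\sum_j\int_0^1m_j\ge\Dir(u)-\frac\eta2-C\sqrt\ell .$$
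Thus $J_0(K)\ge\Dir(u)-\eta$ when $\ell$ is small.
\end{proof}

The area is not continuous under Hausdorff convergence, so we need the following approximation.

\begin{lem}\label{regular}
The value $c(s)$ is unchanged if we use only admissible families for which $t\mapsto\chi_{K(t)}$ is continuous in $L^1$.
\end{lem}
\begin{proof}
Replace $K_i(t)$ by the union of the closed disks with centers $y\in K_i(t)$ and radii $\delta\diam(K_i(t))\dist(y,\R^2\setminus D_2)$. For small $\delta$ the new family is admissible. By \eqref{cont}, $J_s$ increases by at most $o(1)$ as $\delta\to0$, uniformly in $t$.

By the Lebesgue density theorem, almost every point of the new set lies in one of the open disks. Such a point stays in the set when $t$ varies slightly, and a point outside the set stays outside. Dominated convergence gives the continuity in $L^1$.
\end{proof}

\section{Construction of critical configurations}\label{critical}
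The set $Z$ is itself stationary under isotopies, so we need a second deformation to move away from it. Fix $s$ and write $w_K=w_{s,K}$.

A {\em pair} $(L,w)$ consists of a configuration $L$ and a non-negative Lipschitz function $w$ on $\overline D$ which vanishes on $L$ and equals $u$ on $\partial D$. Its energy is
$$E(L,w)=\Dir(w)+s\Pen(w)-|L|\ \ge\ J_s(L).$$
Let $\phi\in C_0^\infty(D_1;[0,1])$ and $\sigma\ge0$. Put $g=\sigma\phi-w$ and $m=\sigma^{-1/2}g^+$, extended by zero outside $D$; for $\sigma=0$ put $m=0$. The {\em opening} of $(L,w)$ is given by $\tilde w=(w-\sigma\phi)^+$ and
$$\tilde L_i=\Big\{x:\ |x-y|\le\diam(L_i)\min_{[y,x]}m\ \text{ for some }y\in L_i\Big\}.$$

The set $\tilde L_i$ is compact and contains $L_i$. It contains the segment $[y,x]$ together with $x$, so it is connected. The new points lie in $\{g>0\}\subset D_1$. Thus $(\tilde L,\tilde w)$ is a pair. Trivial continua are unchanged. Since $m\le\sqrt\sigma$, the configuration moves by at most $C\sqrt\sigma$.

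The opening depends continuously on $(L,w,\sigma)$ when $w$ carries the uniform norm. Indeed, the defining condition is closed. Conversely, if it holds for $x\ne y$, then it holds strictly at the interior points of $[y,x]$, and strict inequality persists under perturbation.

We say that a configuration $K$ {\em can be opened} if there are $\phi$ and $c_0,\delta>0$ such that
$$E(\tilde L,\tilde w)\le E(L,w)-c_0\sigma$$
whenever $\sigma$, $\|w-w_K\|_{L^2}$ and the distance from $L$ to $K$ are less than $\delta$.

\begin{lem}\label{open}
A configuration $K$ can be opened in each of the following cases.
\begin{enumerate}
\item[a)] Some component $A\subset D_1$ of $K$ satisfies $\Delta w_K(A)<\per(A)$.
\item[b)] There is a closed rectangle $Q\subset D_1$, with base of length $l$, such that $\Delta w_K(Q)<2l$, the set $K_*$ avoids the base and the top of $Q$, and $K_*$ meets every segment joining them perpendicularly.
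\end{enumerate}
\end{lem}
\begin{proof}
Let $\Pi=\per(A)$ in case a) and $\Pi=2l$ in case b). Choose $\phi$ equal to $1$ near $A$, respectively near $Q$, with $\int w_K\Delta\phi<\Pi$. Below, $o(1)$ refers to $L\to K$, $w\to w_K$ in $L^2$ and $\sigma\to0$.

We have $\Pen(\tilde w)=\Pen(w)$ and $|\nabla\tilde w|\le|\nabla g|$, and $\nabla\tilde w=0$ on $\tilde L\setminus L$. Hence
$$E(\tilde L,\tilde w)-E(L,w)\le2\sigma\int w\Delta\phi+\sigma^2\Dir(\phi)-\int_{\tilde L\setminus L}(1+|\nabla g|^2).$$
Since $|p|+\tau\le(\frac12+\tau)(1+|p|^2)$ for $\tau\ge0$, it is enough to prove that
\begin{equation}\label{gain}
\int_{\tilde L\setminus L}\big(|\nabla g|+C\sqrt\sigma\big)\ge\sigma(\Pi-o(1)).
\end{equation}

Call $i$ large if $K_i$ is non-trivial. For large $i$, $\diam L_i$ is bounded below. The lines of a given direction which meet one of the other $L_i$ have measure $o(1)$, and we discard them.

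Let $i$ be large, let $y\in L_i$ satisfy $\phi(y)=1$, and let $e$ be a unit vector. There is a unique $x=y+\lambda e$ with $\lambda=\diam(L_i)\min_{[y,x]}m$, and $0<\lambda\le C\sqrt\sigma$. We have $[y,x]\subset\tilde L$, $g(y)=\sigma$ and $\min_{[y,x]}g\le C\sqrt\sigma\lambda$. Therefore
\begin{equation}\label{ray}
\int_{[y,x]}\big(|\partial_eg|+C\sqrt\sigma\big)\ge\sigma .
\end{equation}

a) Let $L^A$ be the union of those $L_i$ for which $K_i\subset A$. The projection of $L_i$ onto $e^\perp$ is an interval converging to the projection of $K_i$. So the lines of direction $e$ which meet $L^A$ have measure $\omega(e)+o(1)$, where $\omega(e)$ is the length of the projection of $A$.

On each such line we apply \eqref{ray} at the last point of $L^A$ with direction $e$, and at the first point with direction $-e$. Apart from their initial points, the two segments are disjoint and miss $L$. Hence
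$$\int_{\tilde L\setminus L}\big(|\partial_eg|+C\sqrt\sigma\big)\ge2\sigma(\omega(e)-o(1)).$$
We integrate over $e\in\partial B_1$. Since $\int|\partial_eg|\,de=4|\nabla g|$, and $\int\omega(e)\,de=2\per(A)$ by Cauchy's formula, we obtain \eqref{gain}.

b) For large $i$, $L_i$ keeps a fixed distance from the base and the top of $Q$. Each component of $L_i\cap Q$ is either all of $L_i$ or meets a lateral side. So the projection of $L_i\cap Q$ to the base consists of at most two intervals. The union of these at most $2N$ intervals is $o(1)$-dense in the base, and therefore has measure $l-o(1)$.

On each perpendicular over this union we apply \eqref{ray} upwards from the highest point of $L\cap Q$ and downwards from the lowest. This gives \eqref{gain}.
\end{proof}

For $0\le\rho\le\chi_K$ and $\xi\in C_0^\infty(D_2;\R^2)$ we define, with $w=w_K$,
\begin{align*}
\delta J(K,\rho;\xi)={}&\int_D(|\nabla w|^2-\rho)\dv\xi-2\nabla w\,D\xi\,\nabla w\\
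&-2s\int_{D\setminus D_1}(w-u)\nabla w\cdot\xi .
\end{align*}

\begin{prop}\label{crit}
For every $\eta>0$ there are $s\in(0,1)$, a configuration $K$ and a measurable function $0\le\rho\le\chi_K$ such that
\begin{enumerate}
\item[1)] $\Pen(w_K)\le4\eta$ and $\Dir(w_K)\le\Dir(u)+|D|+1$,
\item[2)] $\delta J(K,\rho;\xi)=0$ for all $\xi\in C_0^\infty(D_2;\R^2)$,
\item[3)] $K$ cannot be opened.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $N$ and the paths by Proposition \ref{level}. Since $c$ is monotone and $c(1)-c(0)\le\eta$, there is $s\in(0,1)$ at which $c'(s)$ exists and is at most $\eta$. For small $\tau>0$, Lemma \ref{regular} gives an admissible family, with $\chi_{K(t)}$ continuous in $L^1$, such that
\begin{equation}\label{top}
J_s(K(t))+\tau\Pen(w_{s+\tau,K(t)})\le J_{s+\tau}(K(t))\le c(s)+2\eta\tau .
\end{equation}

Let $X$ be the space of all $(K,\rho)$ with $0\le\rho\le\chi_K$, where $\rho$ carries the weak* topology of $L^\infty$. It is compact and metrizable. By \eqref{cont}, each $\delta J(\cdot,\cdot;\xi)$ is continuous on $X$, and the subset $X_0$ defined by 1) is compact. By \eqref{top} and \eqref{cont}, for small $\tau$,
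\begin{equation}\label{near}
J_s(K(t))\ge c(s)-\eta\tau\quad\Longrightarrow\quad(K(t),\chi_{K(t)})\in X_0 .
\end{equation}

Suppose that no point of $X_0$ satisfies both 2) and 3). By compactness there are $c_0>0$ and finitely many continuous functions $\psi_j:X\to[0,1]$, independent of $\tau$, such that $\sum\psi_j\ge1$ on $X_0$ and each $j$ is of one of two types.
\begin{enumerate}
\item[I.] There is a field $\xi_j$ with $\delta J(\cdot,\cdot;\xi_j)\le-c_0$ on $\{\psi_j>0\}$.
\item[II.] There is a configuration $K^j$ which can be opened, with data $\phi_j,c_0,\delta_j$. On $\{\psi_j>0\}$, both $\|w_K-w_{K^j}\|_{L^2}$ and the distance from $K$ to $K^j$ are less than $\delta_j/2$.
\end{enumerate}
Put $\sigma=3\eta\tau/c_0$ and $\sigma_j(t)=\sigma\psi_j(K(t),\chi_{K(t)})$. The $\sigma_j$ are continuous.

First let $\Phi_t={\rm id}+\sum_{\rm I}\sigma_j(t)\xi_j$ and $L(t)=\Phi_t(K(t))$. For small $\tau$, $\Phi_t$ is a diffeomorphism equal to the identity outside $D_2$, so $L(t)$ is admissible. Testing with $w_{K(t)}\circ\Phi_t^{-1}$ gives
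$$J_s(L(t))\le J_s(K(t))-c_0\sum_{\rm I}\sigma_j(t)+o(\sigma).$$
The error is uniform in $t$ because the functions $w_K$ form a compact subset of $W^{1,2}$.

Next we choose pairs $(L(t),w(t))$, with $w(t)$ continuous in the uniform norm, such that
$$E(L(t),w(t))\le J_s(L(t))+\sigma^2,\qquad\|w(t)-w_{L(t)}\|_{L^2}\le\sigma .$$
To do so, approximate each $w_{L(t_0)}$ in $W^{1,2}$ by an element of $G+C_0^\infty(D\setminus L(t_0))$. For $t$ near $t_0$ this function vanishes on $L(t)$ and, by \eqref{cont}, approximates $w_{L(t)}$. Patch these functions with a partition of unity on $T^N$ and take the positive part.

Finally we apply the openings with data $\phi_j,\sigma_j(t)$, for $j$ of type II, one after another. The family remains admissible. The configurations and the functions move by $o(1)$ in total. So for small $\tau$ each opening lowers $E$ by at least $c_0\sigma_j(t)$. The resulting family $\hat K(t)$ satisfies
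$$J_s(\hat K(t))\le J_s(K(t))-3\eta\tau\sum_j\psi_j(K(t),\chi_{K(t)})+o(\tau).$$
By \eqref{top} and \eqref{near}, the right-hand side is at most $c(s)-\eta\tau+o(\tau)$ for every $t$. This contradicts the definition of $c(s)$.
\end{proof}

\section{Convergence}\label{convergence}
Let $s_k,K^k,\rho_k$ be given by Proposition \ref{crit} with $\eta=1/k$, and put $w_k=w_{s_k,K^k}$ and $q_k=q_{w_k}$. The number $N$ depends on $k$. Both $w_k$ and $q_k$ vanish a.e. on $K^k$. By \eqref{complex},
\begin{equation}\label{dbar}
\bar\partial q_k+\partial\rho_k=f_k\ \text{ in }D_2,\qquad|f_k|\le C|\nabla w_k|\chi_{D\setminus D_1}.
\end{equation}

\begin{prop}\label{conv}
The function $w_k$ is continuous in $D_2$, vanishes on $K^k_*\cap D_2$, and is harmonic in $D_1\setminus K_*^k$. As $k\to\infty$,
\begin{enumerate}
\item[1)] $w_k\to u$ locally uniformly in $D_2$,
\item[2)] $q_k\to q$ and $\rho_k\to0$ in $L^3_{\rm loc}(D_1)$.
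\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{dbar}, $q_k$ equals the Cauchy transform of $f_k$, minus the Beurling transform of $\rho_k$, plus a function holomorphic in $D_2$. The first two terms are bounded in $L^4(D_2)$, so the third is bounded in $L^1(D_2)$. Hence $q_k$ is bounded in $L^4_{\rm loc}(D_2)$, and the $w_k$ are locally uniformly H\"older continuous in $D_2$.

By approximation, \eqref{poincare} applies to $w_k$ at each $x\in K_*^k\cap D_2$. Letting $r\to0$ gives $w_k(x)=0$. Since points have zero capacity, $\Delta w_k=s_k(w_k-u)\chi_{D\setminus D_1}$ in $D\setminus K_*^k$.

1) Let $w$ be a locally uniform limit of a subsequence. As $\Pen(w_k)\to0$, $w$ equals $u$ in $D_2\setminus\overline{D_1}$ and is harmonic where it is positive. Let $O$ be a component of $\{u>0\}\cap D_2$. By the maximum principle $O$ meets $D_2\setminus\overline{D_1}$, so $\{w=u\}\cap O$ has non-empty interior. Near a limit point in $O$ of this interior, both functions are positive and hence analytic, so they agree there too. Thus $w=u$ in $O$. Since $\{u>0\}$ is dense, $w=u$.

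2) For $\phi\in C_0^\infty(D_1)$, testing the equation for $w_k$ with $\phi w_k$ gives $2\int\phi|\nabla w_k|^2=\int w_k^2\Delta\phi$. The same identity holds for $u$. By 1), $\nabla w_k\to\nabla u$ in $L^2_{\rm loc}(D_1)$, and the $L^4$ bound yields the claim for $q_k$. Finally $\rho_k\le\chi_{\{w_k=0\}}\to0$ a.e. in $D_1$.
\end{proof}

\begin{lem}\label{modica}
Let $\overline{B_{2r}(x)}\subset D_1\cap\{|\nabla u|<1\}$. Then for large $k$ we have $|\nabla w_k|\le1$ a.e. in $B_r(x)$.
\end{lem}
\begin{proof}
By \eqref{dbar} the form $q_k\,dz-\rho_k\,d\bar z$ is closed in $D_1$. Let $F_k$ be its primitive on $B_{2r}(x)$ with $F_k(x)=0$. By Proposition \ref{conv}, $F_k$ converges in $W^{1,3}$, and hence uniformly, to a primitive of $q\,dz$. The limit has Lipschitz constant less than $1$. So for large $k$,
$$|F_k(z)-F_k(z_1)|<|z-z_1|\quad\text{for all }z_1\in B_r(x),\ z\in\partial B_{2r}(x).$$

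Fix such $k$ and $z_1$, let $\lambda\in\mathbb{C}$ with $|\lambda|>1$, and put
$$f(z)=F_k(z)-F_k(z_1)-\lambda(z-z_1).$$
Then $f$ has winding number $1$ on $\partial B_{2r}(x)$. Outside $K^k$ we have $\bar\partial f=0$. Almost everywhere on $K^k$ we have $\partial f=-\lambda$ and $|\bar\partial f|\le1$. Thus $|\bar\partial f|\le|\lambda|^{-1}|\partial f|$ a.e.

By the Stoilow factorization \cite[Theorem 5.5.1]{AIM}, a $W^{1,2}$ function with this property is a holomorphic function composed with an orientation preserving homeomorphism. Each zero therefore has positive index, and $z_1$ is the only zero of $f$.

As $\lambda$ and $z_1$ were arbitrary, all difference quotients of $F_k$ in $B_r(x)$ have modulus at most $1$. Hence $|\nabla w_k|^2=|\partial F_k|\le1$ a.e. there.
\end{proof}

\begin{lem}\label{small}
Let $Y\subset D_1$ be compact. The diameters of the components of $K^k$ which meet $Y$ tend to $0$ uniformly as $k\to\infty$.
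\end{lem}
\begin{proof}
Otherwise, along a subsequence, there are components $A_k\subset K_*^k$ which meet $Y$ and have diameter bounded below. They contain continua, in a fixed compact subset of $D_1$, which converge to a non-trivial continuum. By Proposition \ref{conv} the limit lies in $Z$. It contains a point $x$ with $q(x)\ne0$.

Take coordinates centered at $x$ whose first axis is tangent to $Z$. For small $l$, the set $Z$ avoids the horizontal sides of $Q_0=[-3l,3l]\times[-l,l]$. By \eqref{strict}, the rectangles $Q_\pm=(\pm[l,2l])\times[-l,l]$ satisfy
$$\mu(Q_\pm)=2l|\nabla u(x)|+o(l)<2l.$$
Fix a small $l$. For large $k$ we have $\Delta w_k(Q_\pm)<2l$, because $\Delta w_k\to\mu$ weakly as measures. Also $w_k>0$ on the horizontal sides of $Q_0$, so $K_*^k$ avoids them.

The continuum $A_k$ comes close to $x$ and leaves $Q_0$. It therefore crosses $Q_+$ or $Q_-$ from one lateral side to the other. By Lemma \ref{open} b), $K^k$ can be opened, which is a contradiction.
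\end{proof}

\begin{lem}\label{convex}
Let $Y\subset D_1$ be compact and let $k$ be large. Let $A$ be a non-trivial component of $K^k$ which meets $Y$, and let $\Sigma$ be its convex hull. Then $\partial\Sigma$ is an analytic Jordan curve contained in $A$, and $w_k=0$ on $\Sigma$. In an exterior neighborhood of $\partial\Sigma$, $w_k$ is positive and analytic up to $\partial\Sigma$, and $|\nabla w_k|=1$ on $\partial\Sigma$.
\end{lem}
\begin{proof}
Write $w=w_k$. By Proposition \ref{conv} and Lemma \ref{small}, $\Sigma$ lies within distance $o(1)$ of $Z\cap Y$. So \eqref{strict} and Lemma \ref{modica} give $|\nabla w|\le1$ near $\Sigma$. By Lemma \ref{open} a),
\begin{equation}\label{mass}
\Delta w(\Sigma)\ge\Delta w(A)\ge\per(A)>0 .
\end{equation}

Let $\hat A$ be the union of $A$ with the bounded components of its complement. By subharmonicity $w=0$ on $\hat A$. Let $\Psi$ map $\{|\zeta|>1\}$ conformally onto $\mathbb{C}\setminus\hat A$, fixing $\infty$. Put $O=\Psi(\{1<|\zeta|<1+\delta\})$, with $\delta$ so small that $w$ is harmonic and $|\nabla w|\le1$ in $O$.

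By \eqref{mass}, $w$ does not vanish identically in $O$, so $w>0$ there. Moreover $|\nabla w|<1$ in $O$. Otherwise the maximum principle would make $w$ affine in $O$. This affine function would be positive on a Jordan curve around $A$ and zero at a point inside, which is impossible.

We claim that $\partial\Sigma\subset A$. If not, then since $\partial\Sigma$ is connected and meets $A$, it contains a point of $O$. Near that point $|\nabla w|$ is bounded away from $1$. With $d=\dist(\cdot,\Sigma)$, the test functions $(1-d/\tau)^+$ then give
$$\Delta w(\Sigma)\le\limsup_{\tau\to0}\frac1\tau\int_{\{0<d<\tau\}}|\nabla w|<\per(A),$$
contrary to \eqref{mass}. Hence $\hat A=\Sigma$.

The positive harmonic function $W=w\circ\Psi$ vanishes on the unit circle. It extends by reflection, and $\nabla W\ne0$ on the circle by Hopf's lemma. Conformal invariance of the flux gives $\Delta w(\Sigma)=\int_{\partial B_1}|\nabla W|$. On the other hand, $\int_{\partial B_r}|\Psi'|\to\per(A)$ as $r\searrow1$. For a rectifiable Jordan curve this is the theorem of F. and M. Riesz \cite[Section 6.3]{P}, and for a segment it follows from the Joukowski map.

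The function $F=\Psi'/(2\partial W)$ is holomorphic in a thin annulus outside the unit circle, and $|F|=1/|(\nabla w)\circ\Psi|\ge1$. By \eqref{mass},
$$\lim_{r\searrow1}\int_{\partial B_r}(|F|-1)|\nabla W|=\per(A)-\Delta w(\Sigma)\le0 .$$
So the harmonic function $\log|F|$ tends to zero in $L^1$ on these circles, and it extends across $\partial B_1$ by odd reflection. Consequently $\Psi$ extends holomorphically across $\partial B_1$, with $|\Psi'|=|\nabla W|\ne0$ there. This excludes the case of a segment, and the lemma follows.
\end{proof}

\begin{prop}\label{classical}
For large $k$, $w_k$ is a classical solution on a domain containing $\overline{D_0}$, and its holes are convex with analytic boundaries.
\end{prop}
\begin{proof}
Apply Lemmas \ref{small} and \ref{convex} to a compact neighborhood $Y\subset D_1$ of $\overline{D_0}$. The finitely many hulls $\Sigma$ have disjoint boundaries. They are not nested, since $w_k$ vanishes on each hull and is positive just outside it. So they are disjoint.

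The union of $\overline{D_0}$ with the hulls meeting it is a continuum in the interior of $Y$. A sufficiently small smooth connected neighborhood $D'$ of this continuum meets $K_*^k$ only in those hulls. Their complement in $D'$ is connected, and $w_k$ is harmonic, non-negative and not identically zero there. Hence it is positive. We finish by shrinking $D'$ slightly.
\end{proof}

\section{Construction of $\epsilon$-solutions}\label{eps}
Strict classical sub- and supersolutions of \eqref{fbp} yield barriers for \eqref{E} by composition with one-dimensional profiles (cf. \cite{BCN,LVW}). To use this near an unstable solution, we add a stabilizing potential and then cancel it by a fixed point argument.

\begin{prop}\label{approx}
Let $U$ be a classical solution on $D'$ and let $D_0\subset\subset D'$. For all small $\epsilon$ there are non-negative solutions $u_\epsilon$ of \eqref{E} in $D_0$ such that $u_\epsilon\to U$ uniformly as $\epsilon\to0$.
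\end{prop}
\begin{proof}
If there are no holes, take $u_\epsilon=U$. Otherwise let $P=D'\cap\{U>0\}$, which is connected, and let $\Gamma$ be the boundary of the holes. Extend $U|_P$ to $H\in C^\infty(\overline{D'})$, negative in the interior of the holes. On $\Gamma$ put $\nu=\nabla H$ and $B\phi=\phi_\nu-H_{\nu\nu}\phi$.

{\em Step 1: the linearized problem.} For a potential $a$ consider
\begin{equation}\label{lin}
-\Delta\phi+a\phi=f\ \text{ in }P,\qquad B\phi=0\ \text{ on }\Gamma,\qquad\phi=0\ \text{ on }\partial D'.
\end{equation}
Its quadratic form is $\int_P(|\nabla\phi|^2+a\phi^2)+\int_\Gamma H_{\nu\nu}\phi^2$. By compactness of the trace we can fix $0\le a\in C_0^\infty(P)$, large on a large compact subset of $P$, for which this form is coercive.

There is also $b\in C_0^\infty(P\setminus\overline{D_0})$ such that \eqref{lin} with potential $b$ has trivial kernel. Indeed, fix a non-zero $b_0\ge0$ in this class. Suppose that $t_jb_0$ has a kernel element $\phi_j$ of $L^2$ norm $1$ for a sequence $t_j\searrow0$. A subsequence converges in $L^2$ to a kernel element $\phi_0$ for the potential $0$. Symmetry of the form gives $\int b_0\phi_j\phi_0=0$, hence $\int b_0\phi_0^2=0$. Since $\phi_0$ is harmonic and $P$ is connected, $\phi_0=0$, a contradiction.

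Let $\mathcal F$ be the space of continuous functions which vanish outside $S=\operatorname{supp}a\cup\operatorname{supp}b$, with the uniform norm. For $f\in\mathcal F$ let $\mathcal Tf$ solve \eqref{lin} with potential $a$. It is bounded by $C\|f\|$ in $W^{2,3}(P)$, and in $C^3$ near $\Gamma$. We extend it into the holes by a linear extension operator which preserves the $C^3$ bound.

The operator $\mathcal Af=(a-b)\mathcal Tf$ is compact on $\mathcal F$. If $f=\mathcal Af$, then $\mathcal Tf$ lies in the kernel for the potential $b$, so $f=0$. Thus $I-\mathcal A$ is invertible.

Finally let $\psi$ solve $-\Delta\psi+a\psi=1$ in $P$, $B\psi=-1$ on $\Gamma$ and $\psi=1$ on $\partial D'$. Testing with $\psi^-$ gives $\psi\ge0$. The equation and the boundary condition then exclude zeros in $\overline P$. Extend $\psi$ to a smooth positive function on $\overline{D'}$.

{\em Step 2: barriers.} Let $r>0$ be small, let $\|f\|\le r$, and put
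$$H_\pm=H+\phi_\pm,\qquad\phi_\pm=\mathcal Tf\pm r^{3/2}\psi .$$
A point with $|H_\pm|\le r^2$ has the form $y+d\nu(y)$, where $y\in\Gamma$ and $d=-\phi_\pm(y)+O(r^2)$. At such a point
\begin{equation}\label{slope}
|\nabla H_\pm|^2=1+2B\phi_\pm(y)+O(r^2)=1\mp2r^{3/2}+O(r^2).
\end{equation}
Furthermore
\begin{equation}\label{bulk}
-\Delta H_\pm+a(H_\pm-U)-f=\pm r^{3/2}+O(r^2)\quad\text{on }\{H_\pm\ge-r^2\}.
\end{equation}
In $P$ this holds without the error term. The other points of this set lie within $O(r)$ of $\Gamma$, and there $\Delta H=O(r^2)$, $\Delta\mathcal Tf=O(r^2)$ and $\Delta\psi=-1+O(r)$.

Let $\lambda_\pm=1\pm r^{3/2}$, and let $\Theta_\pm$ solve $\Theta''=\lambda_\pm\beta(\Theta)$ with $\Theta(t)=t$ for $t\ge1$. Then $(\Theta')^2=1-2\lambda_\pm\int_\Theta^1\beta$. As $t$ decreases, $\Theta_+'$ reaches zero in finite time, at a height in $(0,1)$; we continue $\Theta_+$ to the left as a constant. The function $\Theta_-$ reaches zero with positive slope; we continue it by zero.

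Put $v_\pm=\epsilon\Theta_\pm(H_\pm/\epsilon)$, with $\epsilon$ small depending on $r$. Outside a layer contained in $\{|H_\pm|\le r^2\}$, the function $v_\pm$ is either equal to $H_\pm$ or constant. In the layer we have $a=f=0$ and
$$\Delta v_\pm=\Theta_\pm'(H_\pm/\epsilon)\Delta H_\pm+\lambda_\pm|\nabla H_\pm|^2\beta_\epsilon(v_\pm).$$
The profile $\Theta_+$ is $C^1$, and the corner of $\Theta_-$ is convex. So \eqref{slope} and \eqref{bulk} show that $v_+$ is a weak supersolution and $v_-$ a weak subsolution of
\begin{equation}\label{forced}
-\Delta v+\beta_\epsilon(v)+a(v-U)=f\ \text{ in }D',\qquad v=U\ \text{ on }\partial D'.
\end{equation}

We have $|v_\pm-(H_\pm)^+|\le C(r)\epsilon$. Where $v_->0$, also $H_-\ge-C(r)\epsilon$. Since $H_+-H_-=2r^{3/2}\psi$, it follows for small $\epsilon$ that
$$0\le v_-\le v_+,\qquad|v_\pm-U|\le Cr,\qquad v_\pm=H_\pm\ \text{ on }S.$$
The barriers depend continuously on $f$.

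{\em Step 3: the fixed point.} Let $\Lambda$ be the Lipschitz constant of $\beta_\epsilon$. Given $v\in C(\overline{D'})$ and $\|f\|\le r$, put $\hat v=\max(v_-,\min(v,v_+))$. Let $\tilde v$ solve
$$-\Delta\tilde v+a(\tilde v-U)+\Lambda\tilde v=f+\Lambda\hat v-\beta_\epsilon(\hat v),\qquad\tilde v=U\ \text{ on }\partial D',$$
and set
$$\tilde f=(I-\mathcal A)^{-1}\big[(a-b)(\tilde v-U-\mathcal Tf)\big].$$
Since $t\mapsto\Lambda t-\beta_\epsilon(t)$ is non-decreasing, the comparison principle gives $v_-\le\tilde v\le v_+$. Hence $\|\tilde f\|\le Cr^{3/2}\le r$.

The map $(v,f)\mapsto(\tilde v,\tilde f)$ is continuous, and by elliptic estimates its range is relatively compact. Schauder's theorem provides a fixed point. There $v=\hat v$, so $v$ solves \eqref{forced}, and $\tilde f=f$ means that $f=(a-b)(v-U)$. Thus
$$\Delta v=\beta_\epsilon(v)+b(v-U),$$
which is \eqref{E} in $D_0$. Moreover $v\ge0$ and $|v-U|\le Cr$. This holds for every small $r$ and all $\epsilon<\epsilon(r)$, which proves the proposition.
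\end{proof}

\section{Existence of prescribed degenerate singularities}
We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem A]
2) $\Rightarrow$ 3). For $0<\delta<1$, the function $(1-\delta)u$ is a domain variation solution, because the term with $\chi_{\{u>0\}}$ drops out of \eqref{dv}. It satisfies \eqref{strict}. Apply Propositions \ref{conv} and \ref{classical} to it and let $\delta\to0$.

3) $\Rightarrow$ 4). By Proposition \ref{approx}, the uniform distance on $D_0$ from $u$ to the set of non-negative solutions of \eqref{E} tends to zero as $\epsilon\to0$.

4) $\Rightarrow$ 1) is immediate.

1) $\Rightarrow$ 2) is known. By \cite[Theorem 1.4]{KW}, a non-negative limit $u$ of uniformly bounded solutions in a disk is a domain variation solution. By the same theorem, $\vartheta\le1$ at $\mathcal H^1$-almost every point $x$ where $u(y)=\vartheta|(y-x)\cdot\nu|+o(|y-x|)$ for some $\vartheta>0$ and some unit vector $\nu$. By Lemma \ref{local}, this expansion holds with $\vartheta=|\nabla u(x)|$ at every $x\in Z$ where $q(x)\ne0$. By continuity, $|\nabla u|\le1$ on all of $Z$.
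\end{proof}

\begin{proof}[Proof of Corollary B]
Let $p(z)=\prod_j(z-z_j)^{k_j}$ and $u=a|\re\sqrt p|$. This function is locally Lipschitz, positive a.e., and harmonic where it is positive. Moreover $q_u=a^2(p')^2/(4p)$ is a polynomial. By \eqref{complex}, $u$ is a domain variation solution in $\R^2$. It vanishes at $z_j$ to order exactly $k_j/2>1$.

Suppose that $|\nabla u|\le1$ on $\overline{B_1}$, which holds for small $a$. Then for each $\delta\in(0,1)$, $(1-\delta)u$ satisfies condition 2) of Theorem A on a disk containing $\overline{B_1}$. By condition 4) and a diagonal argument, $u$ is a uniform limit of solutions in $B_1$. This proves 2).

For $p=z^k$ we have $|\nabla u|=\frac{ak}2r^{k/2-1}$, so the same argument applies when $a\le2/k$. When $a>2/k$, the slope exceeds $1$ on a part of $Z\cap B_1$. Limits of uniformly bounded solutions are locally uniform limits by \cite{Caf}, so Theorem A shows that $u$ is not a limit. This proves 1).
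\end{proof}

\begin{remark}
By scaling, the cross $|x_1^2-x_2^2|$ is a limit in $B_R$ exactly when $R\le1/2$, and the triple junction $r^{3/2}|\cos(3\theta/2)|$ exactly when $R\le4/9$. Adding variables gives the corresponding cylindrical limits in every dimension.

Theorem A does not treat zero sets of positive measure, multiply connected domains, or general solutions in dimension $n\ge3$. Simple connectivity was used to find the paths \eqref{path}. The min-max construction is planar: among other things, it relies on non-trivial continua having positive capacity.
\end{remark}

\end{document}
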